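# The sharp arctic parabola theorem: optimal height estimates for lozenge tilings of all trapezoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nordenstam and Young proved that the height function of a random tiling of the Novak half-hexagon of size $N$ is within $o(N)$ of a limit shape with a parabolic arctic curve. The best later bounds of this kind have error $N^\delta$. We prove that the maximal error is $(\sqrt2/\pi+o(1))\log N$. The upper bound holds for every trapezoid with arbitrary dents, and the lower bound holds whenever there is a macroscopic liquid region. We also determine the mean and variance of the height at every vertex of every trapezoid, up to an absolute constant.

## 1. Introduction

Fix integers $a_1<\dots<a_N$, with $N\ge2$. Choose uniformly an array $y^m_i\in\mathbb Z+m/2$, where $0\le m<N$ and $1\le i\le N-m$, subject to
$$y^0=a,\qquad y^m_i<y^{m+1}_i<y^m_{i+1}.$$
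These arrays encode the lozenge tilings of a trapezoid with dents at the $a_i$. The half-hexagon of order $N-1$ in [NY] is the case $a_i=2i-N-1$. The ordinary hexagon is the case of two blocks of consecutive integers.

A *vertex* is a pair $v=(x,m)$ with $1\le m<N$ and $x\in\mathbb Z+(m+1)/2$. Its *height* is
$$h(v)=\#\{i:y^m_i>x\}.$$

### Previous results

The arctic parabola theorem of [NY] determines $h$ on the half-hexagon up to $o(N)$. Limit shapes for more general top rows are described in [P1, DM]. Gaussian free field fluctuations were proved in [P2, BG], and recently for general polygons in [H2]. Convergence as a random distribution does not control the maximum.

The best uniform bounds I know are these.

- For arbitrary boundary data, the martingale argument of [CEP] gives $O(\sqrt{N\log N})$ around the mean.
- Under assumptions on the domain, the error is at most $N^\delta$ for each $\delta>0$. This is known for hexagons ([P2]; see [AT, Proposition 3.17]), for strips whose arctic curve has at most one cusp [H1], and for polygons satisfying a technical condition [AH].

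The leading constant of the maximum is known for the discrete free field [BDG] and for random matrix counting functions (see [BLZ]). To my knowledge it was not known for any lozenge tiling model, including the hexagon.

### New results

A *profile* of the top row is a compactly supported function $\rho:\mathbb R\to[0,1]$ such that
$$\int\rho=N,\qquad \Big|\int_u^\infty\rho-\#\{i:a_i>u\}\Big|\le1\quad\text{for all }u.$$
The *canonical* profile is the indicator of $\bigcup_i[a_i-\frac12,a_i+\frac12]$. Put $I_v=[x-\frac m2,x+\frac m2]$. For $z$ in the upper half-plane $\mathbb H$, define
$$S_v(z)=\int\big(\rho(u)-1_{I_v}(u)\big)\log(z-u)\,du,\qquad H(v)=\inf_\gamma\sup_{z\in\gamma}\frac1\pi\operatorname{Im}S_v(z).$$
Here $\gamma$ runs over paths in $\mathbb H$ from $x-m/2$ to a real point to the right of $I_v$ and of the support of $\rho$.

By Lemma 4 below, $S_v$ has at most one critical point $z_c\in\mathbb H$. If it exists, we call $v$ *liquid*. Then $H(v)=\operatorname{Im}S_v(z_c)/\pi$, which is the usual saddle point formula for the limit shape. Set
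$$D(v)=\begin{cases}(\operatorname{Im}z_c)^2\,|S_v''(z_c)|&v\text{ liquid},\\0&\text{otherwise},\end{cases}\qquad \kappa(v)=\frac{\log(1+D(v))}{2\pi^2}.$$

**Theorem 1.** There is an absolute constant $C$ such that, for every top row, profile, vertex and $s\in\mathbb R$,
$$\Big|\log\mathbb E\,e^{s(h(v)-H(v))}-\tfrac12\kappa(v)s^2\Big|\le C(|s|+|s|^3),$$
$$|\mathbb Eh(v)-H(v)|\le C,\qquad|\operatorname{Var}h(v)-\kappa(v)|\le C.$$
Moreover, $D(v)\le C\min(m,N-m)$.

No regularity is assumed. The theorem holds at edges, cusps, tangency points and corners.

**Theorem 2.** (a) For every top row, every profile and all $y\ge0$,
$$\mathbb P\Big(\max_v|h(v)-H(v)|>\frac{\sqrt2}{\pi}\log N+y\Big)\le Ce^{-2\sqrt2\,\pi y},$$
with $C$ absolute.

(b) Consider top rows and profiles $\rho_N$ supported in $[-C_*N,C_*N]$, with $\rho_N(N\,\cdot)\to\rho_\infty$ weakly. Assume that the limiting liquid region is nonempty. That is, for some interval $I$ of length in $(0,1)$, the function $\int(\rho_\infty-1_I)(u)(z-u)^{-1}du$ has a zero in $\mathbb H$. Then, in probability,
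$$\frac{\max_v(h-H)}{\log N}\to\frac{\sqrt2}{\pi},\qquad\frac{\min_v(h-H)}{\log N}\to-\frac{\sqrt2}{\pi}.$$

For the half-hexagon write $(\xi,\eta)=(x/N,m/N)$. Inside the parabola $\xi^2<1-\eta$, put
$$r=\sqrt{1-\eta-\xi^2},\qquad w=\frac{\eta(\xi+\mathrm ir)}{2(1-\eta)},$$
$$\pi\mathfrak h=\tfrac12\arg(w+\xi+1)+\tfrac12\arg(w+\xi-1)+(\xi-\tfrac\eta2)\arg(w+\tfrac\eta2)-(\xi+\tfrac\eta2)\arg(w-\tfrac\eta2).$$
Elsewhere put $r=0$, with $\mathfrak h=0$ to the right of the parabola and $\mathfrak h=1-\eta$ to its left.

**Corollary 3 (sharp arctic parabola theorem).** For the half-hexagon,
$$\frac{\max_v|h(v)-N\mathfrak h(\xi,\eta)|}{\log N}\to\frac{\sqrt2}\pi\quad\text{in probability}.$$
Uniformly over all vertices, $\mathbb Eh=N\mathfrak h+O(1)$ and
$$\operatorname{Var}h=\frac1{2\pi^2}\log\Big(1+\frac{2N\eta r^3}{\sqrt{1-\eta}\,(\eta^2+4r^2)}\Big)+O(1).$$

The proof identifies each root of $\mathbb E\,t^{h(v)}$ with the cross-ratio of a conformal quadrilateral, and locates the roots by potential theory. The quadrilateral is a face of the *net* of a real rational function, a tool due to Eremenko and Gabrielov [EG].

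### Results used

Throughout, $c,C$ are positive constants, absolute except in Section 6. Finite subsets of the circle $\mathbb R\cup\{\infty\}$ are *separated* if they lie in disjoint closed arcs.

**(E)** [EGSV, Theorem 1′]. Suppose a rational function of degree $n\ge1$ is constant on each of several separated sets $A_i$, and $\sum(|A_i|-1)\ge2n-2$. Then it becomes real after composition with a Möbius map. (The theorem is stated with equality; delete points to reduce to that case. The case $n=1$ is trivial.)

**(K)** Koebe and Beurling estimates [GM, Po]. Let $f$ map the unit disc conformally onto $Q$, with $f(0)=0$ and $|f'(0)|=\varepsilon$. Then:

- $\varepsilon/4\le\operatorname{dist}(0,\partial Q)\le\varepsilon$;
- seen from $0$, the harmonic measure of $\partial Q\setminus B(0,r)$ is at most $C\sqrt{\varepsilon/r}$, and that of $\partial Q\cap B(z,r)$ is at most $C\sqrt{r/|z|}$;
- for connected $E\subset Q$, we have $\operatorname{diam}f^{-1}(E)\le C\sqrt{\operatorname{diam}E/\varepsilon}$.

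**(T)** The Carleman–Tsuji inequality [T, Chapter III]. Let $u\ge0$ be continuous and subharmonic in the disc, and let $4r_0\le r<1$. Suppose $u$ vanishes outside an open set that meets $|z|=t$ in angular measure $\alpha(t)<2\pi$ for $r_0\le t\le r$. Then
$$\max_{|z|=r}u\ge c\exp\Big(\pi\int_{2r_0}^{r/2}\frac{dt}{t\,\alpha(t)}\Big)\max_{|z|=r_0}u.$$

We also use Stoilow factorization, compactness of normalized quasiconformal maps, the FKG–Holley inequalities and the Gärtner–Ellis theorem.

## 2. Harmonic functions with one saddle

Fix points $e_1,\dots,e_4$ in cyclic order on the unit circle. Call a bounded function $\beta$ on the circle *admissible* if it is continuous at the $e_i$ and monotone between them, with weak maxima at $e_1,e_3$ and weak minima at $e_2,e_4$.

Let $\vartheta=\operatorname{Re}\Phi$ be its Poisson integral, with $\Phi=\sum c_nz^n$. Define
$$\tau=\inf_{\gamma:e_2\to e_4}\sup_\gamma\vartheta,\qquad j_-=\max(\beta(e_2),\beta(e_4)),\qquad j_+=\min(\beta(e_1),\beta(e_3)).$$
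Using the endpoints, and paths close to the circle, we see that $j_-\le\tau\le j_+$.

Put $D=\frac\pi4(1-|z_c|^2)^2|\Phi''(z_c)|$ if $\Phi$ has a critical point $z_c$, and $D=0$ otherwise. Put $\kappa=\log(1+D)/2\pi^2$. These quantities are Möbius invariant. For $\vartheta=\operatorname{Im}S_v/\pi$ on $\mathbb H$, the quantities $\tau,D,\kappa$ are $H(v),D(v),\kappa(v)$.

**Lemma 4.** Let $\beta,\beta^*$ be admissible for the same points $e_i$.

(a) We have $|\Phi'|\le C(|c_1|+|c_2|)$ on $|z|\le3/4$.

(b) If $\beta$ is nonconstant, $\Phi$ has at most one critical point. If it exists, it is nondegenerate and $j_-<\tau=\vartheta(z_c)<j_+$.

(c) If $|\beta-\beta^*|\le B$, then $|\tau-\tau^*|\le B$ and $D^*\le C(D+B)$.

(d) If $\beta^*\le\beta$, then $\tau^*\le\tau$, and either $D/2\le D^*\le2D$ or $\tau-\tau^*\ge c\max(D,D^*)$.

(e) We have $j_-+cD\le\tau\le j_+-cD$.

*Proof.* (a) The measure $\nu=d\beta$ has Fourier coefficients $\nu_n=\int z^{-n}d\nu=\mathrm i\pi nc_n$ for $n\ge1$, and $\nu_0=0$. Let $p(z)=\sum_{|l|\le2}p_lz^l$ be the unimodular multiple of $z^{-2}\prod(z-e_i)$ that is real on the circle and makes $\mu=p\nu$ nonnegative. Then
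$$|\mu_n|\le\mu_0\le C(|c_1|+|c_2|).$$
Multiplying series gives
$$\Psi(z):=\mathrm i\pi z\Phi'(z)p(z)=\frac{p_{-2}\nu_1}z+(p_{-1}\nu_1+p_{-2}\nu_2)-p_2\nu_{-1}z+\sum_{n\ge1}\mu_nz^n.$$
Since $|p|\ge c$ on $|z|=3/4$, this proves (a).

(b) Move a critical point to $0$. Then $\nu_{\pm1}=0$, and $\operatorname{Re}\Psi$ is a positive multiple of the Poisson integral of $\mu\ne0$. Thus $\Phi'(z)/z$ never vanishes, which gives uniqueness and nondegeneracy.

By the maximum principle, the two sectors of $\{\vartheta<\vartheta(0)\}$ at $0$ lie in different components. For the same reason, each component reaches a continuity point of $\beta$ where $\beta<\vartheta(0)$. By monotonicity of $\beta$, one component contains a neighbourhood of $e_2$ and the other a neighbourhood of $e_4$. Likewise, the two sectors of $\{\vartheta>\vartheta(0)\}$ lead to $e_1$ and $e_3$. Every path from $e_2$ to $e_4$ crosses every path from $e_1$ to $e_3$, so (b) follows.

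(c), (d) The statements about $\tau$ alone are immediate. Suppose $D>0$ and normalize $z_c=0$. By (a),
$$\Phi'(z)=\Phi''(0)\,z\,(1+O(|z|)).\tag{1}$$
Cauchy's estimates and Rouché's theorem give an absolute $c_0$ with the following property. If $|\vartheta-\vartheta^*|\le c_0D$ on $|z|\le1/2$, then $\vartheta^*$ has a critical point in $|z|<1/10$, and $D/2\le D^*\le2D$. Exchanging the two functions gives (c).

For (d), suppose $D\ge D^*$; the other case is symmetric. Put $W=\vartheta-\vartheta^*\ge0$. If $3W(0)\le c_0D$, Harnack's inequality and the preceding paragraph apply.

Otherwise consider $\vartheta-tW$ for $0\le t\le c_0D/(3W(0))<1$. It has admissible boundary values and a critical point $z_t$ with $|z_t|<1/10$. Its critical value has $t$-derivative $-W(z_t)\le-W(0)/2$. Hence $\tau-\tau^*\ge c_0D/6$.

(e) Apply (d) to compare $\beta$ with $\min(\beta,j_-)$ and with $\max(\beta,j_+)$. By (b), both have $D=0$. Their values of $\tau$ are $j_-$ and $j_+$. ∎

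By (1), there is a *Morse coordinate* $\zeta$ in which
$$\vartheta=\tau+D\operatorname{Re}\zeta^2.$$
It is conformal on a hyperbolic disc of absolute radius about $z_c$, and $|\zeta|$ is comparable there to the hyperbolic distance from $z_c$.

## 3. The generating function and its roots

A *configuration* consists of four nonempty finite sets $L<M<R<Y$ of reals, with $|L|+|R|=|M|+|Y|=d$. Define
$$T(t)=\det\Big[\frac{t^{1(a\in R,\,b\in Y)}}{a-b}\Big]\Big/\det\Big[\frac1{a-b}\Big],\qquad a\in L\cup R,\quad b\in M\cup Y.$$

Write $(A_1,A_2,A_3,A_4)=(M,R,Y,L)$, with indices modulo $4$. Choose $e_i$ in the gap between $A_i$ and $A_{i+1}$. Let $\beta$ be the step function with $\beta(e_2)=0$ that jumps by $+1$ at the points of $M\cup Y$ and by $-1$ at the points of $L\cup R$. It is admissible, so it defines $\tau,D,\kappa$ and
$$j_-=\max(0,|R|-|M|),\qquad j_+=\min(|R|,|Y|).$$
Expanding the determinant shows that only the powers $t^j$ with $j_-\le j\le j_+$ occur in $T$.

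Write $\Pi_A(z)=\prod_{b\in A}(z-b)$. Row scaling and column operations give
$$T(t)\propto\det\Big[\,\Pi_Y(a)a^i\ \ (0\le i<|M|)\ \Big|\ t^{1(a\in R)}\Pi_M(a)a^i\ \ (0\le i<|Y|)\,\Big]_{a\in L\cup R}.\tag{2}$$

**Lemma 5.** Given a vertex $v$, let $L$ and $R$ consist of the $a_i$ to the left and to the right of $I_v$. Let $M$ consist of the integers in $I_v$ that are not among the $a_i$. Let $|Y|=N-m$ and send all points of $Y$ to $+\infty$. Then $T(t)\to\mathbb E\,t^{h(v)}$. If $L$, $M$ or $R$ is empty, then $h(v)=j_-=j_+$ deterministically.

*Proof.* Put $\delta\phi(y)=\phi(y+\frac12)-\phi(y-\frac12)$. If $\phi_0=1$, subtracting consecutive rows gives
$$\det[\phi_i(a_l)]_{i\ge0}=\sum_{y\text{ interlacing }a}\det[\delta\phi_i(y_l)]_{i\ge1}.$$
Let $P=\Pi_{I_v\cap\mathbb Z}$, which has degree $m$. Apply the identity $m$ times to the functions
$$1,z,\dots,z^{m-1},\qquad t^{1(z>x)}P(z)z^i\quad(0\le i<N-m).$$
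Since $P$ vanishes on $I_v\cap\mathbb Z$, for $y\in\mathbb Z+m/2$ we have
$$\delta^m\big[t^{1(z>x)}Pz^i\big](y)=t^{1(y>x)}\,\delta^m[Pz^i](y).$$
The polynomial $\delta^m[Pz^i]$ has degree exactly $i$. So the original determinant is a constant multiple of
$$\sum_{y^1,\dots,y^m}t^{h(v)}\prod_{i<l}(y^m_l-y^m_i).$$
The Vandermonde product is proportional to the number of ways to complete the array. The sum is therefore proportional to $\mathbb E\,t^{h(v)}$.

Now eliminate the rows with $a_l\in I_v$, using a basis of the polynomials of degree less than $m$ whose last $|M|$ elements vanish at these points. What remains is (2) with $\Pi_Y$ replaced by $1$. This is the limit of (2) after normalizing at $t=1$. If $L$, $M$ or $R$ is empty, it is a multiple of $t^{N-m}$, $t^{|R|}$ or $1$, respectively. ∎

By (2), a number $t\ne0$ is a root of $T$ exactly when there are polynomials $U,V$ of degree less than $d$, not both zero, such that
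$$V=w_iU\ \text{ on }A_i,\qquad(w_1,w_2,w_3,w_4)=(\infty,t,0,1).\tag{3}$$
For $w_i=\infty$ this means $U=0$. The four values are distinct because $T(1)=1$.

Call the points of the $A_i$ *marked*. The *faces* of a real rational function $w$ are the components of $\mathbb H\setminus w^{-1}(\mathbb R\cup\{\infty\})$.

**Lemma 6.** Every nonzero root $t$ is negative. The solution of (3) is unique up to a scalar, and $w=V/U$ is real of degree $d-1$. It has no critical point in $\mathbb H$ or at a marked point, and it maps each closed face homeomorphically onto a closed half-plane.

Exactly one face $Q$ has four marked boundary points $x_i\in A_i$. Every other face has two, one in some $A_i$ and one in $A_{i+1}$.

*Proof.* We first allow $g\in\{3,4\}$ separated sets with distinct values $w_i$, each set of size at most $d$, and with $2d$ points in total.

If $w$ were constant, $U$ and $V$ would have at least $d$ common zeros, which is impossible. Discard the $k$ marked points that are common zeros. The degree $n$ of $w$ satisfies $1\le n\le d-1-k$. By (E), we may make $w$ real with a Möbius map.

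Suppose a face $\Omega$ covers its half-plane $n_\Omega$ times and touches $g_\Omega$ of the sets. By reflection symmetry, $\sum n_\Omega=n$. Along the outer boundary of $\Omega$, the value of $w$ turns monotonically around the circle at most $n_\Omega$ times. Marked points are visited in cyclic order, and two consecutive visits to the same set require a full turn. So there are at most $n_\Omega+g_\Omega-1$ visits.

Planarity gives $\sum(g_\Omega-2)_+\le g-2$, as for noncrossing polygons in a $g$-gon. Therefore
$$2d-k\le\sum_\Omega(n_\Omega+g_\Omega-1)\le2n+g-2\le2d-2k+g-4.\tag{4}$$
This is impossible for $g=3$. For $g=4$ it forces $k=0$ and equality throughout. Thus $n=d-1$, every $n_\Omega=1$, every $g_\Omega\ge2$, and $\sum(g_\Omega-2)=2$. Each marked point is visited exactly once, so it is not critical.

Suppose two faces had $g_\Omega=3$. They would share a diagonal, say $\{A_1,A_3\}$, and no face could join $A_2$ to $A_4$. Counting marked points would give $|A_1|+|A_3|>|A_2|+|A_4|$, which is false. This proves the description of the faces. On each face the inverse of $w$ extends continuously to the closed half-plane, and the extension is necessarily injective.

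Join an interior point of each face to its marked points. These disjoint trees cut $\mathbb H$ into pieces, each meeting at most two faces. A critical point in $\mathbb H$ would touch at least four distinct faces, so there is none.

The original $w$ takes the values $\infty,0,1$ at real points, so it was already real. The cyclic order of the values on $\partial Q$ gives $t<0$. Finally, two independent solutions of (3) would have a nonzero combination with a marked common zero, contradicting $k=0$. ∎

The marked points between $x_i$ and $x_{i+1}$ are paired by the faces, and their jumps cancel. So $\beta$ jumps between the same two values $j-1$ and $j$ at all four $x_i$. Call $j$ the *index* of the root. It satisfies $j_-<j\le j_+$.

**Lemma 7.** Each index $j_-<j\le j_+$ belongs to exactly one root $-1/\lambda_j$, which depends continuously on the configuration. Hence
$$T(t)=t^{j_-}\prod_{j_-<j\le j_+}\frac{1+\lambda_jt}{1+\lambda_j}.\tag{5}$$

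*Proof.* Fix the four cardinalities. The space of configurations is then connected.

Along a convergent sequence of configurations, nonzero roots cannot tend to $0$ or $\infty$. Otherwise, passing to a limit in (3) would merge two adjacent sets. Dividing all values by $t$ first would merge the other two instead. One of these two unions has at most $d$ points, which contradicts (4) for $g=3$. So the number of nonzero roots is constant, and the ordered roots are continuous.

By uniqueness, $w$ also varies continuously, with constant degree. The tree joining the four points $x_i$ inside $Q$ contains no critical point, so it persists under perturbation. The index of each ordered root is therefore constant.

There are at most $j_+-j_-$ nonzero roots. It thus suffices to realize each index $j$ in some configuration. Put
$$(b_1,b_2,b_3,b_4)=(|R|-j,\ j-1,\ |Y|-j,\ j-1-|R|+|M|).$$
Then $b_i\ge0$ and $|A_i|=1+b_{i-1}+b_i$.

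Take a closed upper half-plane marked at $w_1,\dots,w_4$, with $t=-1$. For each $i$, attach a chain of $b_i$ half-planes, alternately lower and upper, each marked at $w_i$ and $w_{i+1}$. Glue along compact intervals lying alternately in the open arc $(w_i,w_{i+1})$ and in the complementary open arc. The result is a disc. Doubling it and uniformizing gives a real rational function of degree $1+\sum b_i=d-1$. It solves (3) for a configuration of the given cardinalities, with index $j$. ∎

## 4. Locating a root

**Proposition 8.** Let $s=\log\lambda_j$ and $\ell=1+|s|$. Then
$$|\tau-j-s\kappa|\le C\ell^2.$$

*Proof.* Map the $w$-half-plane to the unit disc so that the $w_i$ become the vertices of a rectangle. Its side ratio is $e^{s/2}$. So the arcs $J_i$ from $w_i$ to $w_{i+1}$ have length at least $ce^{-\ell}$.

Map the $z$-half-plane to the unit disc so that $f=(w|_Q)^{-1}$ fixes $0$. Put $\varepsilon=|f'(0)|\le1$.

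**Step 1: an exact formula.** Each component of the complement of $\overline Q$ in the disc is a Jordan domain, cut off by a crosscut contained in some $f(J_i)$. It contains a face, so its boundary contains $e_i$. There is thus at most one component for each $i$. Call it the *channel* $\Omega_i$; it may be empty.

The harmonic measure of $J_i$ is
$$\omega_i=\frac1\pi\arg\frac{w-w_{i+1}}{w-w_i}+\text{const}.$$
By Lemma 6, $w$ omits $w_i$ and $w_{i+1}$ in $\Omega_i$ and on its crosscut. So $\omega_i$ continues harmonically from $Q$ into $\Omega_i$. Set $u_i=\omega_i-1$ in $\Omega_i$ and $u_i=0$ elsewhere.

The function $u_i$ vanishes on the crosscut. Along the circle between $x_i$ and $x_{i+1}$, it jumps by $+1$ at points of $A_i$ and then by $-1$ at points of $A_{i+1}$. Hence $u_i$ is nonnegative and subharmonic in the disc. Define
$$\tilde\vartheta=\begin{cases}j-1+\omega_1+\omega_3&\text{on }\overline Q,\\ j+u_i=j-1+\omega_i&\text{on }\Omega_i,\ i\text{ odd},\\ j-1-u_i=j-\omega_i&\text{on }\Omega_i,\ i\text{ even}.\end{cases}$$
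This function is bounded and continuous in the disc. It has boundary values $\beta$ away from the marked points.

Inside $Q$, it differs from its harmonic continuation out of $\Omega_i$ by $(-1)^{i+1}\omega_{i+2}$. Its distributional Laplacian in the disc is therefore $\pi^{-1}f_*\sigma$, where
$$d\sigma(w)=(-1)^{i+1}\Big(\int_{J_{i+2}}\frac{|dw'|}{|w-w'|^2}\Big)|dw|\qquad\text{on }J_i.$$
With the Green function $G(z,z')=\log|(1-\bar zz')/(z-z')|$, we obtain
$$\vartheta(z)-\tilde\vartheta(z)=\frac1{2\pi^2}\int G(z,f(w))\,d\sigma(w).\tag{6}$$

The masses of $\sigma$ are Möbius invariant, so we can compute them with the values in (3). They equal $\log(1+\lambda_j)$ on each odd arc and $-\log(1+1/\lambda_j)$ on each even arc. Thus $\sigma$ has total mass $2s$, total variation at most $C\ell$, and density at most $Ce^{\ell}$.

By (K), for every $z\in\mathbb C$,
$$\Big|\log\frac{|f(w)-z|}{\max(|z|,\varepsilon)}\Big|\le y$$
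outside a set of $w$ of arclength at most $Ce^{-y/2}$. Apply this at $z$ and at $1/\bar z$ in (6). Since $\int_0^\infty\min(\ell,e^{\ell-y/2})\,dy\le C\ell^2$, we get
$$\vartheta(z)-\tilde\vartheta(z)=\frac s{\pi^2}\log\frac1{\max(|z|,\varepsilon)}+O(\ell^2).\tag{7}$$

**Step 2: the case $\varepsilon\le e^{-C_0\ell}$.** Here $C_0$ is a large absolute constant, chosen after the other constants in this step. Put $\Theta=\vartheta-j-\pi^{-2}s\log(1/\varepsilon)$. By (7),
$$|\Theta-(\tilde\vartheta-j)|\le C\ell^2+\ell\log_+(|z|/\varepsilon).\tag{8}$$
The disc $|z|<\varepsilon/4$ lies in $Q$, so $|\Theta|\le C\ell^2$ there. Consequently
$$|c_1|\le C\ell^2/\varepsilon,\qquad|c_2|\le C\ell^2/\varepsilon^2.\tag{9}$$

We next bound $|c_2|$ from below. Let $r_0=\varepsilon e^{C_1\ell}$ with $C_1$ large. By (K), $f$ sends at least half of each $J_i$ into $|z|<r_0/2$. Along the crosscut, the Laplacian of $u_i$ has density
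$$\frac1\pi\int_{J_i^c}\frac{|dw'|}{|w-w'|^2}\ge c$$
with respect to $|dw|$. Jensen's formula gives $\max_{|z|=r_0}u_i\ge ce^{-\ell}$.

All four channels therefore meet every circle $|z|=t$ with $r_0\le t<1$. Their angular measures satisfy $\sum\alpha_i\le2\pi$. Hence $\pi/\alpha_i\ge1/2$ and $\sum\pi/\alpha_i\ge8$. For $4r_0\le r<1$, (T) gives
$$\min_i\max_{|z|=r}u_i\ge ce^{-\ell}(r/r_0)^{1/2},\qquad\max_i\max_{|z|=r}u_i\ge ce^{-\ell}(r/r_0)^2.\tag{10}$$
Take $r=1/2$ in the second bound, and use (8) and Lemma 4(a). This yields
$$|c_1|+|c_2|\ge e^{-C\ell}\varepsilon^{-2}-C\ell^2/\varepsilon.$$
With (9), and for $C_0$ large, we obtain $|c_2|=\varepsilon^{-2}e^{O(\ell)}$ and $|c_1/c_2|\le\varepsilon e^{C\ell}$. Lemma 4(a) and Rouché's theorem now give a critical point with $|z_c|\le\varepsilon e^{C\ell}$, and $D\asymp|c_2|$. Thus
$$\log(1+D)=2\log(1/\varepsilon)+O(\ell).\tag{11}$$

Consider the Morse disc $\Delta=\{|\zeta|<\varepsilon e^{C_2\ell}\}$. On $\Delta$, the right side of (8) is at most $B=C(1+C_2)\ell^2$. If $C_2$ is large, the first bound in (10) shows that each $u_i$ exceeds $2B+2$ somewhere in $\Delta$.

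Suppose $\Theta(z_c)>B+1$. Then $\Delta\cap\{\Theta>B+1\}$ is star-shaped in the coordinate $\zeta$, hence connected. But it lies in $\Omega_1\cup\Omega_3$ and meets both, which is a contradiction. The even channels similarly exclude $\Theta(z_c)<-B-1$. Hence
$$\tau=j+\pi^{-2}s\log(1/\varepsilon)+O(\ell^2),$$
and (11) finishes this case.

**Step 3: the case $\varepsilon>e^{-C_0\ell}$.** Now (7) gives $|\vartheta-\tilde\vartheta|+1\le B:=C\ell^2$ everywhere. There is a path from $e_2$ to $e_4$ on which $\tilde\vartheta\le j$, and a path from $e_1$ to $e_3$ on which $\tilde\vartheta\ge j-1$. So $|\tau-j|\le B$. It remains to show that $D\le e^{C\ell}$.

We use the following fact. *There is $\eta_0>0$ such that no smooth map $g$ of the unit disc satisfies $g_\zeta\ne0$, $|g_{\bar\zeta}|\le\frac12|g_\zeta|$ and $|\operatorname{Re}g-\operatorname{Re}\zeta^2|\le\eta_0$.*

Indeed, such a map factors as a quasiconformal self-map of the disc fixing $0$, followed by a locally injective holomorphic function. Suppose there were examples with $\eta_0\to0$, normalized by $\operatorname{Im}g(0)=0$. Compactness and Hurwitz's theorem would give a local homeomorphism with real part $\operatorname{Re}\zeta^2$. This is impossible, because the zero set of $\operatorname{Re}\zeta^2$ is not an arc near $0$.

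Suppose now that $D>e^{C_3\ell}$, with $C_3$ large. The Morse disc $\Delta=\{|\zeta|^2<B/(\eta_0D)\}$ has diameter at most $C\ell/\sqrt D$. Let $b$ be the least length of the arcs $J_i$. By (K), for every component $E$ of $\Delta\cap Q$, the diameter of $w(E)$ is at most an arbitrarily small multiple of $b$.

Let $g_i$ be the holomorphic function on $Q$, continued into $\Omega_i$, with real part $j-1+\omega_i$ for odd $i$ and $j-\omega_i$ for even $i$. Thus
$$g_i=\frac{(-1)^i}{\pi\mathrm i}\log\frac{w-w_i}{w-w_{i+1}}+\text{const}.$$
Its derivative never vanishes, by Lemma 6. Define $g$ locally on $\Delta$ as follows.

- On $\Omega_i$, use $g_i$.
- If $\overline{w(E)}$ meets no closed arc other than $J_i$, use $g_i$ on $E$.
- Otherwise $w(E)$ is very close to a corner $w_i$. After adjusting an imaginary constant, $g_i-g_{i-1}$ vanishes at $w_i$ and has $w$-derivative $O(1/b)$ nearby. Use $g_{i-1}+\chi\,(g_i-g_{i-1})$ on $E$. Here $\chi\in[0,1]$ is a fixed smooth function of the angle at $w_i$, equal to $1$ near $J_i$ and to $0$ near $J_{i-1}$.

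In the last case the added term has differential $O(1/b)$, while $|dg_{i-1}/dw|\asymp|w-w_i|^{-1}\gg1/b$. So the two differential conditions in the fact hold.

These local definitions agree up to imaginary constants. Since $\Delta$ is simply connected, they patch to a smooth map $g$ with $|\operatorname{Re}g-\tilde\vartheta|\le1$. After rescaling $\Delta$ to the unit disc, the map $\eta_0(g-\tau)/B$ contradicts the fact. ∎

## 5. Proofs of Theorems 1 and 2(a)

**Proposition 9.** For every configuration and every $s\in\mathbb R$,
$$n(s):=j_-+\#\{j:\lambda_j>e^s\}=\tau-s\kappa+O(1+s^2).$$

*Proof.* Contract $M\cup R$ towards $e_1$ by a factor $\delta\downarrow0$. This decreases $\beta$. Expand the numerator of $T$ in products of minors of its four blocks. By Cauchy's determinant formula, its coefficient of $t^j$ is $O(\delta^{E(j)})$, where
$$E(j)=\binom j2+\binom{j-|R|+|M|}2-(|R|-j).$$
The denominator has exact order $\delta^{E(j_-)}$, and $E$ is strictly increasing for $j\ge j_-$. So $T\to t^{j_-}$, and every $\lambda_j\to0$. Symmetrically, contracting $R\cup Y$ towards $e_2$ increases $\beta$ and sends every $\lambda_j$ to $\infty$.

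Suppose $\lambda_j\ge e^s$. Stop the first contraction when $\lambda_j=e^s$, and mark the resulting quantities with a star. Proposition 8 gives
$$\tau^*=j+s\kappa^*+O(1+s^2).$$
We have the elementary inequality
$$|s|\log(1+X)\le cX+C(1+s^2)\qquad(X\ge0).\tag{12}$$
Hence either alternative in Lemma 4(d) gives $\tau-\tau^*\ge s(\kappa-\kappa^*)-C(1+s^2)$. Therefore
$$\lambda_j\ge e^s\ \Longrightarrow\ j\le\tau-s\kappa+C(1+s^2).$$
The second contraction gives
$$\lambda_j\le e^s\ \Longrightarrow\ j\ge\tau-s\kappa-C(1+s^2).$$
Finally, Lemma 4(e) and (12) show that $\tau-s\kappa$ is within $C(1+s^2)$ of $[j_-,j_+]$. These three statements prove the proposition. ∎

**Proof of Theorem 1.** Put $\Lambda(s)=\log T(e^s)$ and $\psi(y)=e^y/(1+e^y)^2$. By (5) and Proposition 9,
$$\Lambda'(s)=\int n(y)\psi(y+s)\,dy=\tau+s\kappa+O(1+s^2),$$
$$\Lambda''(0)=\int n(y)\psi'(y)\,dy=\kappa+O(1).$$

Now let $Y\to+\infty$ as in Lemma 5. Take $e_4,e_1$ to be the ends of $I_v$, and fix $e_2$ far to the right and $e_3$ far to the left. The boundary functions converge from above to
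$$\beta_\infty(u)=\#\{i:a_i>u\}-\#\{b\in I_v\cap\mathbb Z:b>u\}.$$
Their Poisson integrals converge uniformly on bounded sets, so $\tau\to\tau_\infty$. By Lemma 4(d), eventually $\kappa=\kappa_\infty+O(1)$.

Thus the two estimates hold for $\log\mathbb E\,e^{sh(v)}$, with $\tau_\infty$ and $\kappa_\infty$ in place of $\tau$ and $\kappa$. In the deterministic cases of Lemma 5 they hold by Lemma 4(e).

The boundary values of $\operatorname{Im}S_v/\pi$ are $\int_u^\infty(\rho-1_{I_v})$. They are admissible because $0\le\rho\le1$, and they differ from $\beta_\infty$ by at most $2$. By Lemma 4(c),
$$\tau_\infty=H(v)+O(1),\qquad\kappa_\infty=\kappa(v)+O(1).$$
This gives the mean and the variance. Integrating the estimate for $\Lambda'$ gives the exponential moments. The bound on $D(v)$ follows from Lemma 4(e), since $j_+-j_-\le\min(m,N-m)$. ∎

**Proof of Theorem 2(a).** By Theorem 1, we may replace $H$ by $\mathbb Eh$. In each row, both $h$ and $\mathbb Eh$ are nonincreasing in $x$, take values in $[0,N]$, and agree outside a finite range. Up to an error of $1$, it suffices to examine the endpoints of the intervals on which $\lfloor\mathbb Eh\rfloor$ is constant. There are $O(N^2)$ such vertices in all.

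For $s=\pm2\sqrt2\,\pi$, Theorem 1 gives $\mathbb Ee^{s(h-\mathbb Eh)}\le CN^2$. Since $|s|\sqrt2/\pi=4$, Markov's inequality and a union bound finish the proof. ∎

## 6. Proof of Theorem 2(b)

We use a multiscale scheme in the spirit of [BDG]. Let $\mathcal F_b$ be generated by rows $0,\dots,b$. Given $\mathcal F_b$, the remaining rows form a uniform array with top row $y^b$. Theorem 1 therefore applies conditionally.

Arrays with a given top row form a distributive lattice. By FKG–Holley, increasing functions are positively correlated, and $\mathbb E[h(v)\mid\mathcal F_b]$ is increasing in $y^b$ for $b\le m$. The next lemma replaces two-point asymptotics.

**Lemma 10.** Let $v=(x,m)$. Let $\Gamma$ be the length of the open gap between consecutive points of row $m-1$ that contains $x$, or $0$ if there is none. For every row $l$,
$$\sum_{x'}\operatorname{Cov}\big(h(v),h(x',l)\big)\le2m\,\mathbb E\Gamma.$$

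*Proof.* The sum equals $c(l)=\operatorname{Cov}(h(v),X_l)$, where $X_l=\sum_iy^l_i$ and $X_N=0$.

Given all other rows, the $y_i^l$ are independent and uniform on the lattice sites of the disjoint intervals
$$\big(\max(y^{l-1}_i,y^{l+1}_{i-1}),\ \min(y^{l-1}_{i+1},y^{l+1}_i)\big),$$
where nonexistent entries are omitted. The midpoints of these intervals sum to $(X_{l-1}+X_{l+1})/2$. Hence
$$c(l)-\tfrac12\big(c(l-1)+c(l+1)\big)=\mathbb E\operatorname{Cov}\big(h(v),X_l\mid\text{other rows}\big).$$
This vanishes for $l\ne m$. For $l=m$ it lies in $[0,\mathbb E\Gamma]$, because only the interval containing $x$ contributes. Solving with $c(0)=c(N)=0$ gives the bound. ∎

From now on, constants may depend on the sequence of profiles and on the fixed parameters $K,\gamma,s$ below.

**Step 1: regular rows.** By Lemma 4(b), the zero in the hypothesis is simple. The implicit function theorem gives a rectangle $\mathcal R$ in the $(x,m)$-plane, with sides of order $N$, on which
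$$|\partial_x^2H|\le C/N,\qquad c\le-\partial_xH\le1-c.$$
The second bound holds because $-\partial_xH$ is the harmonic measure of $I_v$ seen from $z_c$. Let $\mathcal R'$ be the concentric rectangle of half the size.

Call a row *regular* if $|h-H|\le\log^2N$ on it. Call row $b$ *good* if
$$\mathbb P(\text{all rows }b,b+1,\dots\text{ are regular}\mid\mathcal F_b)\ge1-e^{-\log^2N}.$$
Good rows are regular. By Theorem 2(a) and Markov's inequality, all rows are good with probability tending to $1$.

Let $D_b(v)$ be the quantity $D$ for the array with top row $y^b$ and its canonical profile $\rho^b$. We claim that, for fixed $\delta>0$,
$$D_b(v)\asymp m-b\quad\text{if row $b$ is regular, }v\in\mathcal R',\text{ and }N^\delta\le m-b\le N^{1-\delta}.\tag{13}$$
Put $r=m-b$ and $p=-\partial_xH(x,b)$. For $|u-x|\le cN$, regularity gives
$$\int_u^\infty\rho^b=H(x,b)-p(u-x)+O\big(\log^2N+(u-x)^2/N\big).$$
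For $z$ in a compact subset of $\mathbb H$, split $\int\rho^b(u)(x+rz-u)^{-1}du$ at $|u-x|=\sqrt{rN}$.

By integration by parts, the inner part is $-\mathrm i\pi p+o(1)$. The outer part is $\alpha+o(1)$, with $\alpha$ real and independent of $z$. Moreover $\alpha=O(1)$: on $|u-x|\le cN$ the constant density $p$ cancels by symmetry and the error contributes $O(1)$, as does the range $|u-x|>cN$.

The derivative of the conditional action at $x+rz$ is therefore
$$\alpha-\mathrm i\pi p-\log\frac{z+1/2}{z-1/2}+o(1).$$
The logarithm maps $\mathbb H$ conformally onto the strip $-\pi<\operatorname{Im}<0$. Rouché's theorem gives a zero in a fixed compact subset of $\mathbb H$, with $z$-derivative of order one. This proves (13).

**Step 2: one scale.** Fix an integer $K\ge4$ and $0<\gamma<2$. Put $q=\lfloor N^{1/K}\rfloor$. For $v=(x,m)$, define
$$m_i=q^i\lfloor m/q^i\rfloor,\qquad h_i(v)=\mathbb E[h(v)\mid\mathcal F_{m_i}],\qquad Z_i(v)=\sqrt2\,\pi\,\big(h_{i-1}(v)-h_i(v)\big).$$
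Note that $h_0=h$. Let $\mathcal B$ be the set of vertices in $\mathcal R'$ with $m-m_i\ge q^i/2$ for $1\le i\le K-3$. Considering base-$q$ digits gives $|\mathcal B|\ge cN^2$.

Fix $v\in\mathcal B$ and $s\in\mathbb R$, and put
$$W_i=\mathbb E\big[e^{\sqrt2\pi s(h-h_i)}\mid\mathcal F_{m_i}\big].$$
Then $W_0=1$ and $W_i=\mathbb E[e^{sZ_i}W_{i-1}\mid\mathcal F_{m_i}]$. By Theorem 1 and (13), $W_i\asymp q^{is^2/2}$ whenever row $m_i$ is regular.

Theorem 1 and Jensen's inequality also give, in all cases, $W_i\le N^C$ and $\mathbb E[e^{2sZ_i}\mid\mathcal F_{m_i}]\le N^C$. If row $m_i$ is good, Cauchy–Schwarz shows that the event that row $m_{i-1}$ is irregular contributes negligibly. Hence
$$\mathbb E[e^{sZ_i}\mid\mathcal F_{m_i}]\asymp q^{s^2/2}.$$
By the Gärtner–Ellis theorem, uniformly over $v$ and over good rows $m_i$, for large $N$,
$$\mathbb P\big(Z_i\ge\gamma\log q+1\mid\mathcal F_{m_i}\big)\ge q^{-\gamma^2/2-o(1)}\ge2q^{-2}.\tag{14}$$

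Let $\varphi(y)=\min(1,(y-\gamma\log q)_+)$. Suppose $v,v'\in\mathcal B$ have the same value $m_i=b$. Conditionally on $\mathcal F_b$,
$$0\le\operatorname{Cov}\big(\varphi(Z_i(v)),\varphi(Z_i(v'))\big)\le\operatorname{Cov}\big(Z_i(v),Z_i(v')\big)\le2\pi^2\operatorname{Cov}\big(h(v),h(v')\big).$$
The first two inequalities follow from FKG, since $\varphi(y)$ and $y-\varphi(y)$ are both nondecreasing. For the third, condition on the earlier of the two rows $m_{i-1}$, and use the law of total covariance and FKG.

If row $b$ is good, the conditional expectation of the gap in Lemma 10 is $O(\log^2N)$. Apply that lemma below row $b$, and sum over the $q^i$ possible rows of $v'$. This gives
$$\sum_{v'\in\mathcal B:\ m_i(v')=b}\operatorname{Cov}\big(\varphi(Z_i(v)),\varphi(Z_i(v'))\mid\mathcal F_b\big)\le Cq^{2i}\log^2N.\tag{15}$$

**Step 3: iteration.** Let $\mathcal S_i$ be the set of $v\in\mathcal B$ such that
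$$h_{K-3}(v)\ge H(v)-(\log N)^{2/3},\qquad Z_l(v)\ge\gamma\log q\quad(i<l\le K-3).$$
Put $n_i=q^{2i+5}$. We show by downward induction that $|\mathcal S_i|\ge n_i$ with probability tending to $1$.

For $i=K-3$, Theorem 1 and Chebyshev's inequality show that each $v\in\mathcal B$ belongs to $\mathcal S_i$ with probability $1-o(1)$. This suffices because $|\mathcal B|\ge cq^{2K}$.

For the inductive step, order the vertices by row and then by position. Take the first $n_i$ elements of $\mathcal S_i$, or all of them if there are fewer. Discard those whose row $m_i$ is not good, and call the remaining set $\mathcal S'$. The event $\{v\in\mathcal S'\}$ belongs to $\mathcal F_{m_i(v)}$. Put
$$\Sigma=\sum_{v\in\mathcal S'}\Big(\varphi(Z_i(v))-\mathbb E\big[\varphi(Z_i(v))\mid\mathcal F_{m_i(v)}\big]\Big).$$
Grouped according to the value of $m_i(v)$, the terms are martingale differences. By (15),
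$$\mathbb E\Sigma^2\le Cn_iq^{2i}\log^2N=o(n_{i-1}^2).$$
With probability tending to $1$, we have $|\mathcal S'|=n_i$ and $|\Sigma|\le n_{i-1}$. Then (14) gives
$$|\mathcal S_{i-1}|\ge2q^{-2}n_i+\Sigma\ge n_{i-1}.$$

So $\mathcal S_0$ is nonempty with probability tending to $1$. Each of its elements satisfies
$$h(v)-H(v)\ge\frac{\gamma(K-3)}{\sqrt2\,\pi}\log q-(\log N)^{2/3}.$$
Let $\gamma\uparrow2$ and $K\to\infty$, and combine with Theorem 2(a). This proves the statement about the maximum. The same argument applied to $-h$, with decreasing functions, proves the statement about the minimum. ∎

## 7. Proof of Corollary 3

The function $\rho=\frac12 1_{[-N,N]}$ is a profile of the half-hexagon. Rescale by $N$, and put $w=z-\xi$ and $b=\eta/2$. Then
$$S'(z)=\frac12\log\frac{z+1}{z-1}-\log\frac{w+b}{w-b},\qquad e^{2S'}-1=\frac{2P(w)}{(z-1)(w+b)^2},$$
where $P(w)=(1-\eta)w^2-\eta\xi w+\eta^2/4$.

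Since $\operatorname{Im}S'\in(-\pi/2,\pi)$, the critical points in $\mathbb H$ are exactly the roots of $P$ there. Such a root exists if and only if $\xi^2<1-\eta$, and it is the $w$ of Section 1. Evaluating $\operatorname{Im}(S-zS')$ at this point gives $H=N\mathfrak h$ inside the parabola.

At the root, $(z-1)(w+b)^2=(z+1)(w-b)^2$, and so both sides equal $(w^2-b^2)^2/(\eta w)$. Also
$$|P'(w)|=\eta r,\qquad|w|^2=\frac{\eta^2}{4(1-\eta)},\qquad|w^2-b^2|^2=\frac{\eta^4(\eta^2+4r^2)}{16(1-\eta)^2}.$$
Substituting in $S''=P'(w)/((z-1)(w+b)^2)$ gives
$$D(v)=\frac{2N\eta r^3}{\sqrt{1-\eta}\,(\eta^2+4r^2)}.$$

Inside the parabola, $\mathfrak h$ is $1$-Lipschitz in $\xi$. It tends to $1-\eta$ at the left boundary and to $0$ at the right boundary. Since $\mathbb Eh$ is monotone in $x$ with values in $[0,N-m]$, the estimate $\mathbb Eh=N\mathfrak h+O(1)$ extends to all vertices. By Theorem 1, $H=N\mathfrak h+O(1)$ everywhere. The corollary now follows from Theorems 1 and 2. ∎

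## References

[AH] A. Aggarwal, J. Huang, *Edge statistics for lozenge tilings of polygons, II: Airy line ensemble*, arXiv:2108.12874.

[AT] A. Aggarwal, F. Toninelli, *Mixing times for Glauber dynamics of lozenge tilings of the hexagon*, arXiv:2605.26664.

[BDG] E. Bolthausen, J.-D. Deuschel, G. Giacomin, *Entropic repulsion and the maximum of the two-dimensional harmonic crystal*, Ann. Probab. 29 (2001).

[BG] A. Bufetov, V. Gorin, *Fluctuations of particle systems determined by Schur generating functions*, Adv. Math. 338 (2018).

[BLZ] P. Bourgade, P. Lopatto, O. Zeitouni, *Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices*, arXiv:2312.13335.

[CEP] H. Cohn, N. Elkies, J. Propp, *Local statistics for random domino tilings of the Aztec diamond*, Duke Math. J. 85 (1996).

[DM] E. Duse, A. Metcalfe, *Asymptotic geometry of discrete interlaced patterns: Part I*, arXiv:1412.6653.

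[EG] A. Eremenko, A. Gabrielov, *Rational functions with real critical points and the B. and M. Shapiro conjecture in real enumerative geometry*, Ann. of Math. 155 (2002).

[EGSV] A. Eremenko, A. Gabrielov, M. Shapiro, A. Vainshtein, *Rational functions and real Schubert calculus*, Proc. Amer. Math. Soc. 134 (2006); arXiv:math/0407408.

[GM] J. Garnett, D. Marshall, *Harmonic Measure*, Cambridge University Press, 2005.

[H1] J. Huang, *Edge statistics for lozenge tilings of polygons, I: Concentration of height function on strip domains*, arXiv:2108.12872.

[H2] J. Huang, *Height fluctuation for lozenge tilings of polygons*, arXiv:2609.04789.

[NY] E. Nordenstam, B. Young, *Domino shuffling on Novak half-hexagons and Aztec half-diamonds*, arXiv:1103.5054.

[P1] L. Petrov, *Asymptotics of random lozenge tilings via Gelfand–Tsetlin schemes*, Probab. Theory Related Fields 160 (2014).

[P2] L. Petrov, *Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field*, Ann. Probab. 43 (2015).

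[Po] Ch. Pommerenke, *Univalent Functions*, Vandenhoeck & Ruprecht, 1975.

[T] M. Tsuji, *Potential Theory in Modern Function Theory*, Maruzen, 1959.
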